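\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\Div{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\supp{\operatorname{supp}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Non-uniqueness for the Game $p$-Laplacian in the Plane\\ with a Smooth Nonnegative Source}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $1<p<\infty$, $p\ne2$, we construct a $C^\infty$ function $f$ on a disc, positive except at the centre, such that the Dirichlet problem for the game $p$-Laplacian with source $f$ and zero boundary data has two viscosity solutions. The example extends from the plane to every dimension. Both solutions are limits of solutions with strictly positive smooth sources. As a consequence, no convergent approximation scheme can be uniformly stable with respect to the source.
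\end{abstract}

\section{Introduction}

The game $p$-Laplacian $\Delta_p^Gu=\frac1p|Du|^{2-p}\Div(|Du|^{p-2}Du)$ describes the small step limit of tug-of-war with noise \cite{PS}. When the players also exchange a running payoff, the limiting value is expected to solve
\begin{equation}\label{dir}
-\Delta_p^Gu=f\ \text{ in }\Omega,\qquad u=F\ \text{ on }\partial\Omega .
\end{equation}
Both the study of the game and its numerical approximation depend on whether this problem determines $u$.

For $1<p<\infty$, uniqueness is known when $f\equiv0$ \cite{JLM} and when $f$ never vanishes \cite{LW,KMP}. Solutions with continuous $f$ are of class $C^{1,\alpha}$ \cite{APR}. For $p=\infty$ there is a counterexample with a sign-changing source \cite{PSSW}, and uniqueness holds generically \cite{AS}. Uniqueness for finite $p$, even under the assumption $f\ge0$, is the first open problem listed by Parviainen in \cite[Section 7]{Pa}.

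The same gap appears in the numerical literature. Falcone, Finzi Vita, Giorgi and Smits \cite{FFGS} introduced a semi-Lagrangian scheme for \eqref{dir} in the plane, based on $p$-averages. They assume that $f$ is either identically zero or never zero, and prove convergence for $f\equiv0$ and $p\ge2$. Other monotone approximations are studied in \cite{Ob,TMP}. These convergence proofs follow Barles and Souganidis \cite{BS} and rest on a comparison principle.

We show that this assumption on $f$ cannot be relaxed to $f\ge0$. Already in the plane, and for every finite $p\ne2$, uniqueness fails for a smooth source with a single zero. This answers the question in \cite{Pa} in the negative.

When $f>0$, uniqueness holds because $\lambda v$ is a strict supersolution whenever $v$ is a solution and $\lambda>1$. We build sources with a fine structure which makes this strictness almost invisible on a large scale. Three effects are combined:
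\begin{itemize}
\item A very concentrated source responds to the ambient slope differently from a diffuse one.
\item A cloud of small sources partly screens itself. Iterating this effect produces sources which act on a function almost in proportion to its slope.
\item For $p\neq 2$ the screening depends on the direction of the slope, and this keeps the iteration under control.
\end{itemize}
After $j$ iterations the defect in proportionality is exponentially small in $j$, while the derivatives of the source grow only like $e^{Cj^2}$. Such growth can be afforded near a point where the barriers vanish like $e^{-c/|z|}$.

Several tools have well-known origins. The replacement of a density by small inclusions follows Cioranescu and Murat \cite{CM}. The iteration of a small nonlinear gain through many scales is in the spirit of Wolff \cite{Wo}. The special role of $\log|Du|$ in the plane is familiar from $p$-harmonic measure \cite{BL}, and the symmetrization in Section~7 is that of Melnikov \cite{Me}.

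Section~2 recalls the notion of solution and states the main theorem. In Section~3 we define the building blocks, called cells, and show how to assemble them. Section~4 contains the iteration. The two solutions are constructed in Section~5, and Section~6 draws the consequences for approximation schemes. Two model problems are treated in an appendix.

\section{Game $p$-Laplacian}

Throughout, $1<p<\infty$ and $p\ne2$. For $\xi\ne0$ we set
\[
A(\xi)=I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2},\qquad Nw=-\tr\big(A(Dw)D^2w\big)=-p\,\Delta_p^Gw .
\]
The factor $p$ can be absorbed in the source, so we work with $N$. We use the standard notion of viscosity solution, which in the plane is Definition~2.1 of \cite{FFGS}.

\begin{defi}
A continuous function $u$ satisfies $Nu\le f$ if, at every point where a $C^2$ function $\varphi$ touches $u$ from above,
$-\tr(A(e)D^2\varphi)\le f$. Here $e=D\varphi$ if $D\varphi\ne0$; otherwise the inequality is required for some unit vector $e$. The inequality $Nu\ge f$ is defined symmetrically, and a solution satisfies both. A term $|Du|$ in such an inequality is read as $|D\varphi|$.
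\end{defi}

We need two standard facts for a smooth bounded domain $\Omega$.
\begin{itemize}
\item[(A)] Let $Nu\le f_1$ and $Nv\ge f_2$ in $\Omega$, with all four functions continuous on $\overline\Omega$ and $f_1<f_2$. If $u\le v$ on $\partial\Omega$, then $u\le v$ in $\Omega$. In particular, solutions with a positive source are unique \cite{LW,KMP}.
\item[(B)] For smooth $f$ there is a solution of $Nu=f$ vanishing on $\partial\Omega$, whose H\"older norm on $\overline\Omega$ is bounded in terms of $\sup|f|$. Solutions are stable under uniform convergence of $u$ and $f$.
\end{itemize}
For (B), replace $\xi\otimes\xi/|\xi|^2$ by $(\xi\otimes\xi+\eta I/n)/(|\xi|^2+\eta)$, apply \cite[Chapter 15 and Corollary 9.29]{GT}, and let $\eta\to0$.

\begin{theo}\label{main}
Let $n\ge2$, $1<p<\infty$ and $p\ne2$. There are a smooth bounded domain $\Omega\subset\R^n$ and a nonnegative $f\in C^\infty(\overline\Omega)$ such that \eqref{dir} with $F=0$ has two different viscosity solutions $u^+$ and $u^-$.

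If $n=2$, then $\Omega$ is a disc and $f$ vanishes only at its centre. If $n\ge3$, then $\Omega$ is a solid torus of revolution and $f$ vanishes only on a sphere of dimension $n-2$.

Moreover, there are smooth $f_k\ge0$, converging to $f$ with all derivatives, and positive constants $\delta_k^\pm\to0$, such that the unique solutions with sources $f_k+\delta_k^\pm$ converge uniformly to $u^\pm$.
\end{theo}

Except at the end of Section~5, the construction takes place in the plane. We denote points by $z$, regard gradients as complex numbers, and write a dot for the Euclidean scalar product. The symbol $B_r$ denotes the disc of radius $r$ about the origin. The positive constants $c,C,K$ may change from line to line.

\section{Construction of the cells}

It is convenient to measure the source relative to the slope, by means of
\[
\K w=Nw/|Dw| ,
\]
which does not change when $w$ is multiplied by a positive constant. The fundamental solution of $-\tr(A(\xi)D^2\,\cdot)$ is
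\[
\Gamma_\xi(z)=-\frac{\log|z|_\xi}{2\pi\sqrt{p-1}},\qquad |z|_\xi^2=A(\xi)^{-1}z\cdot z .
\]
Far from a compactly supported source, a solution with slope $\xi$ looks like
\[
\ell_{\xi,m}(z)=\xi\cdot z+m|\xi|\,\Gamma_\xi(z),
\]
and we call $m$ its \emph{strength}. A cell will record the strengths which one source produces at two different slopes.

Fix $L=L(p)$ such that $\min_{|z|=1}\Gamma_\xi\ge\max_{|z|=L}\Gamma_\xi+1$ for all $\xi$. Let $R_0=R_0(p)$ be a large constant, to be fixed in the proof of Lemma~\ref{hom}. We always write $\zeta=x+iy$.

\begin{defi}\label{cell}
Let $|\zeta|\le1$, $|s|\le1$ and $\delta>0$. A \emph{$\delta$-cell of type $(\zeta,s)$} consists of a radius $R\in[R_0,1/\delta]$, a source $0\le f\in C_c^\infty(B_R)$, and functions $u,v\in C(\overline B_{LR})$ with $|u|,|v|\le1/\delta$, such that
\begin{equation}\label{C1}
Nu+\delta(1+|Du|)\le f\le Nv-\delta(1+|Dv|)\quad\text{in }B_{LR},
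\end{equation}
and both $g=u-\ell_{e^\zeta,e^s}$ and $g=\ell_{1,1}-v$ satisfy
\begin{equation}\label{C2}
\min_{|z|=R}g>\max_{|z|=LR}g+R^{-1/4}.
\end{equation}
We denote by $S(\zeta)$ the supremum of the $s$ for which a cell of type $(\zeta,s)$ exists.
\end{defi}

Roughly, \eqref{C2} says that $u$ has strength greater than $e^s$ and $v$ has strength less than $1$. The defining properties persist if $\delta$ or $s$ is decreased, or if $(\zeta,s)$ is slightly perturbed. Hence any compact set of types with $s<S(\zeta)$ is realized by finitely many cells. Reflection in the real axis turns type $(\zeta,s)$ into type $(\bar\zeta,s)$.

Our aim is a cell with $\zeta>0$ fixed and $s$ arbitrarily close to $0$. The first lemma replaces the two different sources of a smooth pair by a single source made of small cells.

\begin{lem}\label{hom}
Let $O\subset\R^2$ be open, $0<\delta\le\kappa\le1$ and $\delta\le\frac12$. Let $u,v\in C^2(O)$ have nonvanishing gradients, with $Du=e^{\zeta(z)}Dv$ and $|\zeta|\le1$. Let $\phi\ge0$ and $s$ be $C^1$ functions, with $|s|\le1$ and with $\supp\phi$ compact and at distance at least $\delta$ from $\partial O$. Assume that $\phi$, $|D\phi|$, $|Ds|$, $|D^2u|/|Du|$ and $|D^2v|/|Dv|$ are at most $1/\delta$, and that
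\[
\K u\le e^s\phi-4\kappa,\qquad \K v\ge\phi+4\kappa\quad\text{in }O .
\]
Assume also that for each $z\in\supp\phi$ there is a $\delta$-cell of type $(\zeta(z),s(z))$, with source $f_z$.

Then there are $\tilde u,\tilde v\in C(O)$ and $0\le f\in C_c^\infty(O)$ such that
\[
N\tilde u+\kappa(|Du|+|D\tilde u|)\le f\le N\tilde v-\kappa(|Dv|+|D\tilde v|)\quad\text{in }O .
\]
The differences $\tilde u-u$ and $\tilde v-v$ have compact support and are bounded by $\delta|Du|$ and $\delta|Dv|$. For some $K=K(p)$ and all $l\ge0$,
\[
|D^lf|\le\delta^{-K(l+1)}|Dv|\,\sup_z\|D^lf_z\|_\infty .
\]
\end{lem}

\begin{proof}
Let $d$ be a large power of $\delta$, and let $h=d^{3/4}$. We write $O^*(\tau)$ for a quantity bounded by $C\delta^{-C}\log(1/d)\,\tau$, with $C=C(p)$. Let $z_k$ be the points of $d\,\mathbb Z^2$ at which $\phi\ge\delta/10$, and let $R_k$ be the radius of the cell given at $z_k$. Put
\[
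a_k=d^2\phi(z_k),\qquad b_k=e^{s(z_k)}a_k,\qquad \xi_k=Du(z_k).
\]
We first modify $u$ outside the discs $|z-z_k|<R_ka_k$, and then insert the cells.

\emph{The corrector.} Let $\varrho_k$ be a smooth probability density supported in $\{|z|_{\xi_k}\le h\}$, given by a fixed profile of $|z|_{\xi_k}/h$. By Newton's theorem, $H_k=\Gamma_{\xi_k}-\Gamma_{\xi_k}*\varrho_k$ vanishes outside that ellipse. Away from the origin, $\tr(A(\xi_k)D^2H_k)=\varrho_k$ and $|D^lH_k|\le C|z|^{-l}$ for $l=1,2$. With $\chi\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$, set
\[
Y(z)=\sum_k|\xi_k|\Big[b_kH_k(z-z_k)+b_k^{3/2}\chi\Big(\frac{z-z_k}d\Big)|z-z_k|_{\xi_k}^{-1/2}\Big].
\]

Fix $z$. Let $z_k$ be the nearest of the chosen points, and put $r=|z-z_k|\ge R_ka_k$ and $b=b_k$. Only points within distance $Ch$ of $z$ contribute to $Y$, and at these $\xi_j=Du(z)(1+O^*(h))$. After division by $|Du(z)|$, the term with index $k$ has gradient at most $Cb/r$ and Hessian at most $Cb/r^2$. For the other terms, the sum of the norms of the gradients is $O^*(h)$ and that of the Hessians is $O^*(1)$. For large $R_0$ we thus have $|DY|\le|Du|/2$ and
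\[
|A(Du+DY)-A(\xi_j)|\le Cb/r+O^*(h).
\]
Since $\tr(A(\xi)D^2|z|_\xi^{-1/2})=\frac14|z|_\xi^{-5/2}$, it follows that
\begin{align*}
\frac{N(u+Y)}{|Du|}\le\K u&-\sum_j\frac{|\xi_j|}{|Du|}\,b_j\varrho_j(z-z_j)-c\,\frac{b^{3/2}}{r^{5/2}}\mathbf 1_{\{r<d/4\}}\\
&+C\,\frac{b^2}{r^3}+O^*\Big(\frac{hb}{r^2}\Big)+O^*(d^{1/2}).
\end{align*}
The sum is a Riemann sum for $e^s\phi$. Its error is at most $\delta/3$ from the omitted lattice points, plus $O^*(d/h+h)$.

If $r\ge d^{5/4}$, the last three terms are $O^*(d^{1/4})$. If $r<d^{5/4}$, the ratios of the first two of them to $b^{3/2}r^{-5/2}$ are at most $CR_0^{-1/2}$ and $O^*(d^{3/8})$, so they are absorbed when $R_0$ is large. For a sufficiently high power $d$ of $\delta$ we conclude that
\[
N(u+Y)\le(\delta-4\kappa)|Du|\le-\kappa\big(|Du|+|D(u+Y)|\big).
\]
For $v$ we use $\xi_k=Dv(z_k)$ and $b_k=a_k$, and reverse the sign of the terms $b_k^{3/2}$. The same estimates give the opposite inequality.

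\emph{Inserting the cells.} Rotate the cell given at $z_k$ by the argument of $Dv(z_k)$, shrink it by the factor $a_k$, centre it at $z_k$, and multiply its two functions by $a_k|Dv(z_k)|$. Its source is multiplied by $|Dv(z_k)|/a_k$. The margins in \eqref{C1} become larger than those we need, because $\delta/a_k$ is large. The resulting discs have radius $O^*(d^2)$ and are disjoint.

On the annulus $R_ka_k\le|z-z_k|\le LR_ka_k$ we have, up to an additive constant,
\[
u+Y=\ell_{\xi_k,b_k}(z-z_k)+|\xi_k|a_k\big(O(R_k^{-1/2})+O^*(h)\big).
\]
By \eqref{C2}, and again for large $R_0$, we can add a constant to the subsolution of the cell so that it is larger than $u+Y$ on the inner circle and smaller on the outer circle. Let $\tilde u$ be this subsolution in the inner disc, the maximum of the two functions on the annulus, and $u+Y$ elsewhere. Define $\tilde v$ in the same way with a minimum, and let $f$ be the sum of the rescaled sources, which vanish outside the inner discs.

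The viscosity inequalities follow. The relative size of the modifications is $O^*(h^2)$, and the bound on $D^lf$ holds because $a_k\ge\delta d^2/10$.
\end{proof}

The smooth pairs to which we apply this lemma come from a model problem. Fix $0\le\phi\in C_c^\infty(B_1)$ with $\int\phi=1$. For $|\zeta|\le1$, $0\le\epsilon\le1$ and $\|\gamma\|_{C^1(\overline B_2)}\le1$, consider
\begin{equation}\label{mod}
\begin{gathered}
\K w=t\,\phi\,e^{\gamma}|Dw|^{-\epsilon}+\kappa\,(1+|z|^2)^{-5/4}\quad\text{in }\R^2,\\
w=\ell_{e^\zeta,m}+O(|z|^{-1/2})\quad\text{as }|z|\to\infty,
\end{gathered}
\end{equation}
where the strength $m$ is one of the unknowns. The next lemma is proved in the appendix.

\begin{lem}\label{model}
For small $|t|$ and $|\kappa|$, problem \eqref{mod} has a solution $(w,m)$, with $Dw$ close to $e^\zeta$ and a uniform remainder. It depends smoothly on all the parameters, $w$ being taken in $C^2_{\rm loc}$. For $\kappa=0$ and $t>0$ the following hold, and the expansions may be differentiated with respect to the parameters.
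\begin{itemize}
\item[(a)] If $\phi$ is radial and $\gamma=0$, then $\log Dw=\zeta+te^{-\epsilon x}\beta(e^{-iy}z)+O(t^2)$, where $\beta=D(\Gamma_1*\phi)$.
\item[(b)] If $\epsilon=1$ or $\epsilon=p-1$, then $m=te^{-\epsilon x}\int\phi e^\gamma$.
\item[(c)] If $\gamma$ is constant, then $\log m=\Phi_\epsilon(te^{\gamma-\epsilon x},y)$, where
\[
\Phi_\epsilon(t,y)=\log t-\tfrac12(1-\epsilon)(p-1-\epsilon)\,E(y)\,t^2+O(t^3)
\]
and $E(y)=\int\phi\,(\xi\cdot D\Gamma_\xi*\phi)^2$ with $\xi=e^{iy}$.
\item[(d)] The function $\phi$ can be chosen so that $E(0)>0$ and $E'(0)<0$.
\item[(e)] If $\epsilon=0$, the solution for $\zeta$ is $e^x$ times the solution for $iy$.
\end{itemize}
\end{lem}

Fix $\phi$, $\epsilon$ and a small $t>0$. Denote by $w_{\zeta,\gamma}$ and $m(\zeta,\gamma)$ the solution for $\kappa=0$, and put
\[
Z(z)=\log Dw_{\zeta,\gamma}(z)-\log Dw_{0,0}(z).
\]
By smooth dependence, $|Z|\le C(|\zeta|+\|\gamma\|_{C^1})$ on $\overline B_2$. We can now make new cells from old ones.

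\begin{lem}\label{comp}
Let $|\zeta|$, $\|\gamma\|_{C^1}$ and $\eta>0$ be small. Suppose that whenever $|z|\le1$ and $|Z'-Z(z)|\le\eta$ there is a $\delta$-cell of type
$(Z',\,\gamma(z)-\epsilon\Re Z')$. Then there is an $\eta^K$-cell of type $(\zeta,s_0)$, where
\[
s_0=\log\frac{m(\zeta,\gamma)}{m(0,0)}-\eta .
\]
The $l$-th derivatives of its source are at most $(\delta\eta)^{-K(l+1)}$ times the supremum of those of the given cells. The constant $K$ depends only on $p$, $\phi$ and $t$.
\end{lem}

\begin{proof}
Let $u$ solve \eqref{mod} with parameters $(\zeta,\gamma)$ and $\kappa=-\eta^2$. Let $v$ solve it with parameters $(0,0)$ and $\kappa=\eta^2$. Gradients and strengths differ by $O(\eta^2)$ from those for $\kappa=0$, so $Du=e^{Z'(z)}Dv$ with $|Z'-Z|\le\eta$. With $\tilde\phi=t\phi|Dv|^{-\epsilon}$ and $s=\gamma-\epsilon\Re Z'$ we have
\[
\K u\le e^s\tilde\phi-4\eta^3,\qquad \K v\ge\tilde\phi+4\eta^3\quad\text{in }B_2 .
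\]
Apply Lemma~\ref{hom} in $B_2$, with $\eta^3$ in place of $\kappa$ and $\min(\delta,\eta^3)$ in place of $\delta$. Outside $B_2$ the functions are unchanged, and \eqref{mod} provides a margin $\eta^2(1+|z|^2)^{-5/4}$ there.

Now put $m_0=e^{\eta/2}m(0,0)$ and rescale both functions by $w\mapsto w(m_0z)/m_0$. Their strengths become $e^{s_0+\eta/2+O(\eta^2)}$ and $e^{-\eta/2+O(\eta^2)}$. With $R=\eta^{-5}$, the gap in \eqref{C2} is at least $c\eta-CR^{-1/2}$, which exceeds $R^{-1/4}$. On $B_{LR}$ the margins are bounded below by a power of $\eta$, and the functions are bounded by $CR$.
\end{proof}

The iteration starts from two elementary kinds of cells.

\begin{lem}\label{base}
For small $\zeta$ we have $S(\zeta)\ge\max\{-x,\,-(p-1)x\}$.
\end{lem}

\begin{proof}
Take $\epsilon=1$ and $\gamma=0$ in the preceding proof. Then $u$ and $v$ already satisfy $Nu\le t\phi\le Nv$ with strict margins, so no cells need to be inserted. By Lemma~\ref{model}(b) we obtain the type $(\zeta,-x-\eta)$. The second bound comes from a very concentrated source, and is Lemma~\ref{point} in the appendix.
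\end{proof}

\section{Study of the attainable types}

Set $\epsilon_0=\min\{1,p-1\}$. For $x>0$, Lemma~\ref{base} gives only $S(\zeta)\ge-\epsilon_0x$, and by Lemma~\ref{model}(b) the model problem with $\epsilon=\epsilon_0$ and $\gamma=0$ merely reproduces this bound. For $x<0$ the other elementary cell does strictly better. We first carry this advantage around the origin.

\begin{lem}\label{first}
There is $\epsilon_1\in(0,\epsilon_0)$ such that $S(\zeta)\ge-\epsilon_1x$ for all small $\zeta\ne0$.
\end{lem}

\begin{proof}
For $|\omega|=1$ let
\[
\sigma(\omega)=\liminf_{\zeta\to0,\ \zeta/|\zeta|\to\omega}\frac{S(\zeta)+\epsilon_0x}{|\zeta|}.
\]
This function is lower semicontinuous and nonnegative. By Lemma~\ref{base} it is positive when $\Re\omega<0$. It suffices to show that $\sigma>0$ everywhere, for then $S(\zeta)\ge-\epsilon_0x+c|\zeta|$ near $0$. Otherwise there is an open arc $J$ on which $\sigma>0$, with an endpoint $\omega=\omega_1+i\omega_2$ at which $\sigma(\omega)=0$.

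We use the model problem with $\epsilon=\epsilon_0$ and a radial $\phi$ which is positive exactly on a disc. Let $\vartheta$ be the polar angle of $z$. By Lemma~\ref{model}(a), for $\gamma=0$ the derivative of $Z(z)$ with respect to $\zeta$, at $0$ and in the direction $\omega$, is
\begin{equation}\label{der}
\omega-t\,(\epsilon_0\omega_1+\omega_2\partial_\vartheta)\beta(z)+O(t^2).
\end{equation}
The function $b=\Im(\bar\omega\beta)$ is odd in $z$, and is the derivative of $\Gamma_1*\phi$ in the direction $i\omega$.

Suppose that $(\epsilon_0\omega_1+\omega_2\partial_\vartheta)b$ vanished on $\{\phi>0\}$. Then on each circle about the origin in that disc, $b$ would be zero or of one sign, hence zero because it is odd. So $\phi$ would be constant along the direction $i\omega$ in the disc, which is impossible. Thus this odd function takes both signs on $\{\phi>0\}$. For small $t$ there is consequently a closed disc $D\subset\{\phi>0\}$ on which the direction of \eqref{der} lies in a compact subarc of $J$.

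Choose a nonzero $0\le\chi\in C_c^\infty(D)$, put $\bar\chi=\int\phi\chi>0$, and take
\[
\gamma=\tau|\zeta|\,(\chi-\bar\chi/2),\qquad\eta=|\zeta|^2 .
\]
Fix $\tau>0$ small, and let $\zeta$ be small with direction close to $\omega$. For $z\in D$, the numbers $Z'$ in Lemma~\ref{comp} have modulus comparable to $|\zeta|$ and direction in a fixed compact subarc of $J$. Hence
\[
S(Z')\ge-\epsilon_0\Re Z'+c|\zeta|>\gamma(z)-\epsilon_0\Re Z',
\]
where $c$ does not depend on $\tau$. For $z\notin D$ we have $\gamma(z)<0$, and Lemma~\ref{base} gives $S(Z')>\gamma(z)-\epsilon_0\Re Z'$ as well.

The required types form a compact set, so Lemma~\ref{comp} applies with some $\delta>0$. By Lemma~\ref{model}(b) and Jensen's inequality,
\[
S(\zeta)\ge-\epsilon_0x+\log\!\int\!\phi e^\gamma-|\zeta|^2\ge-\epsilon_0x+\tfrac12\tau\bar\chi|\zeta|-|\zeta|^2 .
\]
This contradicts $\sigma(\omega)=0$.
\end{proof}

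For $0\le\epsilon\le\epsilon_1$ the factor $(1-\epsilon)(p-1-\epsilon)$ is bounded below by a positive constant. From now on we take $\phi$ as in Lemma~\ref{model}(d). By Lemma~\ref{model}(c) we can fix a small $t>0$ and $\theta\in(0,1)$ such that
\[
t\,\partial_t\Phi_\epsilon(t,0)\le1-\theta,\qquad\partial_y\Phi_\epsilon(t,0)\ge\theta\qquad(0\le\epsilon\le\epsilon_1).
\]
Therefore, for small $a\ge0$ and $y\ge0$,
\begin{equation}\label{gain}
\Phi_\epsilon(te^{-a},y)-\Phi_\epsilon(t,0)\ge\theta y-(1-\theta)a-C(a^2+y^2).
\end{equation}
In words, a deficit $a$ in the constituent cells becomes a smaller deficit in the new cell, and an angle between the two slopes gives a gain. The case $y<0$ will always be obtained by reflection.

\begin{lem}\label{second}
As $\zeta\to0$ with $x\ge0$, we have $S(\zeta)\ge\theta|y|-o(|\zeta|)$.
\end{lem}

\begin{proof}
Suppose that for some $\epsilon\in(0,\epsilon_1]$,
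\begin{equation}\label{hyp}
S(\zeta)\ge-\epsilon x-o(|\zeta|)\qquad\text{as }\zeta\to0 .
\end{equation}
Take $\gamma=-\tau|\zeta|$ with any fixed $\tau>0$, and $\eta=|\zeta|^2$. Since $|Z'|\le C|\zeta|$, the hypothesis of Lemma~\ref{comp} holds for small $\zeta$. We use \eqref{gain} with $a=\epsilon x+\tau|\zeta|$. As $\tau$ is arbitrary, we get
\begin{equation}\label{concl}
S(\zeta)\ge\theta|y|-(1-\theta)\epsilon x-o(|\zeta|)\qquad\text{for }x\ge0 .
\end{equation}
For $x<0$, Lemma~\ref{base} gives $S(\zeta)\ge-x\ge-(1-\theta)\epsilon x$. So \eqref{hyp} holds with $(1-\theta)\epsilon$ in place of $\epsilon$. Starting from Lemma~\ref{first}, we obtain \eqref{concl} for arbitrarily small $\epsilon$.
\end{proof}

So far the information is infinitesimal in $\zeta$ and says nothing about the size of the sources. A second iteration supplies a fixed range of $\zeta$ and quantitative bounds.

\begin{theo}\label{cells}
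There are positive constants $r,a_0,c,C,K,C_l$ with the following property. Let $a_j=(1-\theta/2)^ja_0$. For every $j\ge0$ and $x\in[2r,4r]$ there is a $c\,a_j^K$-cell of type $(x,-a_j)$ whose source satisfies
\[
\|D^lf\|_\infty\le C_l\,e^{C(l+1)j^2}\qquad\text{for all }l\ge0 .
\]
\end{theo}

\begin{proof}
We use the model problem with $\epsilon=0$ and $\gamma=-a$, for small $a>0$. By Lemma~\ref{model}(e) and smooth dependence, there is a constant $\Lambda$ such that
\begin{equation}\label{move}
|Z(z)-x|+a\le\Lambda a\qquad\text{if }|z|\le1\text{ and }\theta|y|\le a .
\end{equation}
By Lemma~\ref{second} we can choose $r$ and $a_0$ small, with $2\Lambda a_0/\theta\le r$, such that
\[
S(\zeta)>\theta|y|-a_0\qquad\text{for }r\le x\le5r,\ |y|\le r .
\]
We may also assume that the quadratic term in \eqref{gain} is at most $\theta a/4$ when $\theta y\le a\le a_0$.

We prove by induction that cells with the stated bounds exist for all the types
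\[
\big(\zeta,\ \min\{0,\theta|y|-a_j\}\big),\qquad|x-3r|\le r+\frac{2\Lambda}\theta a_j,\quad|y|\le r .
\]
For $j=0$ finitely many cells suffice, and they determine $c$ and the $C_l$.

Assume the claim for $j$, and let $\zeta$ be in the range for $j+1$. If $\theta|y|\ge a_j$, we keep the cell of type $(\zeta,0)$ which we already have. If $\theta|y|<a_j$, we apply Lemma~\ref{comp} with $\gamma=-a_j$ and $\eta=\theta a_j/4$. By \eqref{move}, and because $\frac{2\Lambda}\theta(a_j-a_{j+1})=\Lambda a_j$, all the numbers $Z'$ lie in the range for $j$. Cells of type $(Z',-a_j)$ are therefore available. By \eqref{gain} the new cell has
\[
s_0\ge\theta|y|-(1-\theta)a_j-\frac{\theta a_j}4-\frac{\theta a_j}4=\theta|y|-a_{j+1}.
\]
It is a $(\theta a_j/4)^K$-cell, with $K$ from Lemma~\ref{comp} and independent of $j$. The bound for the $l$-th derivatives of the source is multiplied by at most $e^{C(l+1)(j+1)}$ in this step, which completes the induction.
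\end{proof}

\section{Construction of the two solutions}

We now prove Theorem~\ref{main}. We start from two radial functions whose slopes have a ratio close to $e^{3r}$, and insert better and better cells as we approach the origin.

\emph{The radial pair.} Fix a nonzero $\chi\in C_c^\infty((1,2))$ with $0\le\chi\le1$, and a large integer $k_0$. Let
\[
B=B_{2^{-k_0}},\qquad O_k=\{2^{-k}<|z|<2^{1-k}\},\qquad\phi(z)=\sum_{k>k_0}4^k\chi(2^k|z|).
\]
For a radial function $w$ with $w'<0$ we have
\[
\K w=(p-1)(\log|w'|)'+1/|z| .
\]
Let $v_0$ be a radially decreasing solution of $\K v_0=\phi+4$ in $B\setminus\{0\}$. The integral of $\phi$ across $O_k$ is $c\,2^k$, so
\[
|Dv_0|\le Ce^{-c/|z|}.
\]
The derivatives of $\log|Dv_0|$ grow at most like powers of $1/|z|$. Hence $|Dv_0|$ extends to a smooth function which vanishes to infinite order at $0$.

Define a radial function $u_0$ by
\[
Du_0=e^{x(z)}Dv_0,\qquad x(z)=3r-\frac{9|z|}{p-1},
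\]
and normalize $u_0(0)=v_0(0)=0$. Then $\K u_0=\phi-5$, and $x(z)\in[2r,4r]$ in $B$ when $k_0$ is large. In particular, the boundary values satisfy
\begin{equation}\label{gap}
\alpha^+:=-u_0|_{\partial B}\ >\ \alpha^-:=-v_0|_{\partial B}.
\end{equation}

\emph{The source.} On $O_k$ let $j$ be the smallest integer with $a_j\le4^{-k}$, so that $j\le Ck$. Since $\phi\le4^k$ there, $\K u_0\le e^{-a_j}\phi-4$. By Theorem~\ref{cells} we can apply Lemma~\ref{hom} in $O_k$ with $s=-a_j$, $\kappa=1$ and $\delta=2^{-Ck}$.

Doing this for every $k>k_0$ gives continuous functions $u,v$ and a smooth $f_0\ge0$ on $\overline B\setminus\{0\}$, with
\[
Nu+|Du|\le f_0,\qquad Nv-|Dv|\ge f_0+|Dv_0| .
\]
Near each circle $|z|=2^{-k}$ we have $u=u_0$ and $v=v_0$. On $O_k$,
\[
|u|+|v|\le Ce^{-c2^k},\qquad|D^lf_0|\le C_l\,e^{C(l+1)k^2-c2^k}.
\]
Therefore
\[
f=f_0+\tfrac12|Dv_0|
\]
belongs to $C^\infty(\overline B)$. It is positive except at the origin, where it vanishes to infinite order.

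Set $u(0)=0$. Since $u=o(|z|^2)$, a function touching $u$ from above at $0$ has zero gradient and nonnegative Hessian there. Hence
\begin{equation}\label{sub}
Nu+|Du|\le f\qquad\text{in all of }B .
\end{equation}

\emph{Positive approximations.} Let $\chi_0$ be smooth, with $0\le\chi_0\le1$, equal to $0$ on $B_1$ and to $1$ outside $B_2$. The functions $f_k=\chi_0(2^kz)f$ converge to $f$ with all derivatives. Put $\delta_k^+=2\sup_{|z|\le2^{1-k}}f$, so that $f_k+\delta_k^+>f$.

Next, replace $v$ in $|z|\le2^{-k}$ by the paraboloid $c_k-\beta_k|z|^2$, $\beta_k>0$, which matches $v_0$ to first order on the circle $|z|=2^{-k}$. Call the result $v_k$; then $v_k(0)\to0$. On the paraboloid, $Nv_k-|Dv_k|=2\beta_k(p-|z|)>0$. Near the junction $v_k$ is $C^1$ and piecewise smooth, so the strict inequalities on the two sides hold across it in the viscosity sense. For a sufficiently small $\delta_k^-\in(0,\delta_k^+)$ we obtain
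\begin{equation}\label{super}
Nv_k-|Dv_k|\ge f_k+2\delta_k^-\qquad\text{in }B .
\end{equation}

\emph{Conclusion in the plane.} Let $u_k^\pm$ be the solution of $Nu_k^\pm=f_k+\delta_k^\pm$ in $B$ with zero boundary values. By (A), \eqref{sub} and \eqref{super},
\[
u_k^+\ge u+\alpha^+,\qquad u_k^-\le v_k+\alpha^- .
\]
By (B), along a subsequence both $u_k^+$ and $u_k^-$ converge uniformly to solutions $u^\pm$ of $Nu^\pm=f$ with zero boundary values. By \eqref{gap},
\[
u^+(0)\ge\alpha^+>\alpha^-\ge u^-(0).
\]

\emph{Higher dimensions.} For $n\ge3$ let
\[
\Omega=\{(X_1,X')\in\R\times\R^{n-1}:\ (X_1,|X'|-n)\in B\},
\]
and regard $u,v_k,f,f_k$ as functions on $\Omega$, invariant under rotations of $X'$. Suppose that $\varphi$ touches $u$ from above. In each of the $n-2$ angular directions its first derivative vanishes, and its second derivative is at least $\partial_{|X'|}\varphi/|X'|$. These directions therefore contribute at most
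\[
\frac{n-2}{|X'|}\,|D\varphi|\le|D\varphi|
\]
to $N\varphi$. Applying \eqref{sub} to the restriction of $\varphi$ to the meridian half-plane gives $Nu\le f$ in $\Omega$. In the same way \eqref{super} gives $Nv_k\ge f_k+2\delta_k^-$. The conclusion follows as in the plane. \qed

\section{Consequences for approximation schemes}

Theorem~\ref{main} shows that the comparison principle required in \cite{BS} is false in the class of smooth nonnegative sources. Its last assertion also affects strictly positive sources, for which the solution is unique.

\begin{cor}
Let $\Omega$ and $f$ be as in Theorem~\ref{main}. Suppose that for each smooth $g>0$ a scheme produces functions $T_hg$ which converge uniformly, as $h\to0$, to the solution of \eqref{dir} with source $g$ and $F=0$. Then:
\begin{itemize}
\item[(i)] there are smooth $g_h>0$, converging to $f$ with all derivatives, such that $T_hg_h$ has no limit;
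\item[(ii)] there is no modulus of continuity $\omega$ such that
\[
\|T_h(g+\delta)-T_hg\|_\infty\le\omega(\delta)
\]
for all small $h$, all constants $\delta>0$, and all smooth $g>0$ in a $C^\infty$ neighbourhood of $f$.
\end{itemize}
\end{cor}

\begin{proof}
Choose $h_k\downarrow0$ so that, for $h\le h_k$, both functions $T_h(f_k+\delta_k^\pm)$ are within $1/k$ of the corresponding exact solutions. For (i), take $g_h=f_k+\delta_k^\pm$ when $h_{k+1}<h\le h_k$, with the sign alternating in $k$. For (ii), the two sources differ by a constant which tends to zero, while the distance between the two approximations at $h=h_k$ tends to $\|u^+-u^-\|_\infty>0$.
\end{proof}

The corollary applies to every convergent scheme, whether or not it is monotone. In particular, a stability estimate for the $p$-averaging scheme with $f>0$ cannot be uniform as $\inf f\to0$.

We do not determine whether that scheme, or the value of the game, converges for the fixed source $f$ of Theorem~\ref{main}. Our source vanishes to infinite order, so the case of real-analytic $f\ge0$ is not decided either.

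\section{Appendix: two model problems}

\begin{proof}[Proof of Lemma~\ref{model}]
Write $\xi=e^\zeta$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. Let $\mathcal X$ be the space of $C^{2,1/2}$ functions decaying like $\langle z\rangle^{-1/2}$, and $\mathcal Y$ the space of $C^{0,1/2}$ functions decaying like $\langle z\rangle^{-5/2}$. The H\"older norms are taken at scale $\langle z\rangle$ around each point. Let $\Gamma_\xi^*$ be $\Gamma_\xi$ multiplied by a fixed cutoff which vanishes near $0$ and equals $1$ outside $B_1$. The map
\[
(m,\psi)\mapsto-\tr\big(A(\xi)D^2(m\Gamma_\xi^*+\psi)\big)
\]
is an isomorphism from $\R\times\mathcal X$ onto $\mathcal Y$. Indeed, for $g\in\mathcal Y$ we have $\Gamma_\xi*g-(\int g)\Gamma_\xi^*=O(\langle z\rangle^{-1/2})$, the Schauder estimates control the derivatives, and Liouville's theorem gives injectivity.

We look for $w=\xi\cdot z+m|\xi|\Gamma_\xi^*+\psi$. Since $\tr(A(\xi)D^2\Gamma^*_\xi)$ has compact support and the nonlinear terms are $O(\langle z\rangle^{-3})$, the equation defines a smooth map into $\mathcal Y$. The implicit function theorem gives a unique small solution, depending smoothly on the parameters.

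Let $\kappa=0$. Dividing $w$ by $e^x$ reduces the problem to $|\xi|=1$, with $te^{-\epsilon x}$ in place of $t$; this proves (e). For $|\xi|=1$,
\[
w=\xi\cdot z+t\,\Gamma_\xi*(\phi e^\gamma)+O(t^2),
\]
and (a) follows by rotation.

For (b) and (c), let $|\xi|=1$, $q=1-\epsilon$ and $G(\tau)=\int_1^\tau\rho^{-q-1}d\rho$. The left side of the identity
\begin{align*}
|Dw|^{-q}Nw={}&-\Div\big[\big(|Dw|^{-q}+(p-2+q)G(|Dw|)\big)Dw\big]\\
&+(p-2+q)\,G(|Dw|)\,\Delta w
\end{align*}
equals $t\phi e^\gamma$. The field in brackets is $\xi+A(\xi)(Dw-\xi)+O(|z|^{-2})$, so the divergence term has integral $m$.

Moreover, $\int\Delta w\log|Dw|=0$. To see this, let $H$ be holomorphic near $\bar\xi$, with $H(\bar\xi)=0$ and $H'(\tau)=\log(\tau/\bar\xi)$. The integrand is $2\Re\partial_{\bar z}H(\overline{Dw})$, and $H(\overline{Dw})=O(|z|^{-2})$. We conclude that
\[
t\int\phi e^\gamma=m+(p-2+q)\int\big(G(|Dw|)-\log|Dw|\big)\Delta w .
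\]
The last term vanishes if $q=0$ or $q=2-p$, which proves (b).

For (c) we may take $\gamma=0$. Put $\psi=\Gamma_\xi*\phi$. Since $G(\tau)-\log\tau=-\frac q2(\tau-1)^2+O(|\tau-1|^3)$, the last integral is
\[
-\frac q2\,t^3\int(\partial_\xi\psi)^2\Delta\psi+O(t^4).
\]
We have $\Delta\psi=-\phi-(p-2)\partial_\xi^2\psi$ and $\int(\partial_\xi\psi)^2\partial_\xi^2\psi=0$. Hence
\[
m=t-\tfrac12q(p-2+q)E(y)t^3+O(t^4),
\]
which is (c).

For (d), note that $E\ge0$ is periodic and that rotating $\phi$ translates $E$. It is thus enough to find $\phi$ with $E(0)\ne E(\pi/2)$. Up to a factor independent of $\xi$, the kernel $\xi\cdot D\Gamma_\xi$ is $k_\xi(z)=\xi\cdot z/|z|_\xi^2$. Suppose that the two cubic forms $E(0)$ and $E(\pi/2)$ agreed for all $\phi\ge0$. Polarizing with three disjoint bumps, we would find that
\[
\sum_{\rm cyclic}k_\xi(z_1-z_2)\,k_\xi(z_1-z_3)
\]
is the same for $\xi=1$ and $\xi=i$ at any three distinct points of $B_1$, and by homogeneity at any three distinct points. At the points $0,2,i$ the two values are
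\[
\frac{(p-1)^2}{p+3}\qquad\text{and}\qquad\frac{(p-1)^2}{4p-3},
\]
which differ because $p\ne2$.
\end{proof}

The second model problem is a point source. We write $\Delta_pU=\Div(|DU|^{p-2}DU)$, and denote by $\Psi_\mu$ a radial solution of $-\Delta_p\Psi_\mu=\mu\delta_0$ with $\mu>0$. We use two known facts.
\begin{itemize}
\item In a smooth bounded planar domain containing $0$, the equation $-\Delta_pU=\mu\delta_0$ has a $p$-superharmonic solution with given smooth boundary values, and $DU=D\Psi_\mu+o(|z|^{-1/(p-1)})$ as $z\to0$ \cite{KV,Ma2}.
\item A nonconstant planar $p$-harmonic function is $C^1$, has isolated critical points, and is smooth elsewhere \cite{Ma1}.
\end{itemize}

\begin{lem}\label{point}
For small $\zeta$ we have $S(\zeta)\ge-(p-1)x$.
\end{lem}

\begin{proof}
\emph{The far field.} Let $U$ solve $-\Delta_pU=\mu\delta_0$ in the ellipse $\mathcal E_\rho=\{|z|_\xi<\rho\}$, with $U=\xi\cdot z$ on the boundary, and put $W=U-\xi\cdot z\ge0$. We claim that
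\begin{equation}\label{far}
W(\rho z)\to\mu|\xi|^{2-p}\,\Gamma_\xi(z)\qquad\text{as }\rho\to\infty,
\end{equation}
locally uniformly in $\mathcal E_1\setminus\{0\}$.

Let $k$ be the smaller of $\rho$ and $\min_{\partial\mathcal E_{\rho/2}}W$. By comparison, $T=\min(W,k)$ equals $k$ in $\mathcal E_{\rho/2}$, so $\int|DT|\ge ck\rho$. Testing the equation with $T$ and using Jensen's inequality,
\[
\mu k\ge c\int\big((1+|DT|^2)^{p/2}-1\big)\ge ck^2 .
\]
Thus $k\le C$. Away from $0$, $W$ solves a uniformly elliptic equation in nondivergence form. By the Krylov--Safonov estimates, the functions $W(\rho\,\cdot)$ are locally bounded and equicontinuous in $\overline{\mathcal E}_1\setminus\{0\}$.

In particular $U(\rho z)/\rho\to\xi\cdot z$ locally uniformly in $\mathcal E_1\setminus\{0\}$, and hence in $C^1_{\rm loc}$. By the Schauder estimates, a subsequence of $W(\rho\,\cdot)$ converges in $C^1_{\rm loc}$ to a nonnegative solution of $\tr(A(\xi)D^2\,\cdot)=0$ vanishing on $\partial\mathcal E_1$. By B\^ocher's theorem the limit is a multiple of $\Gamma_\xi$. The flux of $-|DU|^{p-2}DU$ around the origin is $\mu$, and passing to the limit in it identifies the multiple. This proves \eqref{far}, which says that $U$ has strength $\mu|\xi|^{1-p}$.

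\emph{The cell.} Let $s<-(p-1)x$, and choose
\[
e^{s+(p-1)x}<\mu_1<\mu<\mu_2<1 .
\]
Let $U_1$ and $U_2$ be the solutions above for $(e^\zeta,\mu_1)$ and $(1,\mu_2)$. By \eqref{far}, for large $\rho$ and $R=c\rho$ they satisfy \eqref{C2} in the roles of $u$ and $v$.

By the asymptotics at the pole, for a small $r_1$ each of the functions $\Psi_\mu-U_1$ and $U_2-\Psi_\mu$ has its minimum on $|z|=r_1$ larger than its maximum on $|z|=2r_1$. On radially decreasing functions $N$ is the linear operator $-(p-1)w''-w'/|z|$. So there is a smooth radially decreasing $w$, quadratic near $0$ and equal to $\Psi_\mu$ for $|z|\ge r_1$, such that $f=Nw\ge0$ belongs to $C_c^\infty(B_{r_1})$.

To obtain strict margins, take $\eta>0$ small and set
\begin{gather*}
w_1=w+\eta|z|^2,\qquad\widetilde U_1=\max_{|e|\le\eta}\,(U_1+\eta U_1^2)(\cdot+e),\\
w_2=w-\eta|z|^2,\qquad\widetilde U_2=\min_{|e|\le\eta}\,(U_2-\eta U_2^2)(\cdot+e).
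\end{gather*}
In $B_{2r_1}$ we have $Nw_1=f-2p\eta$ and $Nw_2=f+2p\eta$. For $r_1\le|z|\le LR$, Hopf's lemma and compactness show that the extrema above are attained at points where $|DU_1|$, respectively $|DU_2|$, is bounded below. At regular points of a $p$-harmonic function $U$,
\[
N(U\pm\eta U^2)=\mp2(p-1)\eta|DU|^2 .
\]
Hence $\widetilde U_1$ and $\widetilde U_2$ satisfy \eqref{C1} with zero source on that annulus, for some $\delta>0$.

The strict inequalities on the four circles persist for small $\eta$. After adding constants to $w_1$ and $w_2$, we can therefore join $w_1$ to $\widetilde U_1$ by a maximum, and $w_2$ to $\widetilde U_2$ by a minimum, on $r_1\le|z|\le2r_1$. The result is a cell of type $(\zeta,s)$ with source $f$.
\end{proof}

\end{document}
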